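\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\par\medskip}
\newcommand{\Pf}{\noindent{\em Proof.} }
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}

\begin{document}

\title{The Sharp Isoperimetric and Sobolev Inequalities Along the Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent 1. Introduction\\
2. The euclidean model\\
3. The isoperimetric entropy\\
4. The isoperimetric inequality along the Ricci flow\\
5. The Sobolev inequalities along the Ricci flow\\
6. The noncollapsing estimate and blow-up limits\\
Appendix A. Estimates for the model

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge2$, and let the smooth metrics $g(t)$, $0\le t<T\le\infty$, evolve from $g(0)=g_0$ by the Ricci flow
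\begin{equation}
\frac{\partial g}{\partial t}=-2Ric.
\end{equation}
Recall that the minimum of the scalar curvature $R$ is nondecreasing and that $R\ge-\frac n{2t}$. Perelman's logarithmic Sobolev constant [P] is
\begin{equation}\label{mu}
\mu(g,\tau)=\inf\int_M\Big[\tau\Big(\frac{|\nabla v|^2}{v}+Rv\Big)-v\ln v\Big]dvol-\frac n2\ln(4\pi\tau)-n,
\end{equation}
where the infimum is over smooth $v>0$ with $\int_Mv\,dvol=1$. A {\it domain} is a nonempty open set $\Omega$ with smooth, possibly empty, boundary. Its volume is $|\Omega|$ and its boundary area is $|\partial\Omega|$. The volume of the euclidean unit ball is $\omega_n$.

\head{Theorem A} {\it There is a constant $C_n$, depending only on $n$, such that for each $t\in(0,T)$ and each domain $\Omega\subset M$
\begin{equation}\label{iso}
n\omega_n^{\frac1n}e^{\frac{\mu(g_0,t)}n}|\Omega|^{\frac{n-1}n}\le|\partial\Omega|+C_n\int_\Omega\sqrt{R+\frac nt}\,dvol.
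\end{equation}
Consequently, for all $u\in W^{1,1}(M)$,
\begin{equation}\label{sobA}
n\omega_n^{\frac1n}e^{\frac{\mu(g_0,t)}n}\|u\|_{\frac n{n-1}}\le\int_M\Big(|\nabla u|+C_n\sqrt{R+\frac nt}\,|u|\Big)dvol.
\end{equation}
Apart from $\mu(g_0,t)$, all quantities refer to $g(t)$.}
\medskip

No curvature bound is assumed, and the Ricci tensor does not appear. The inequality is optimal in three respects.
\begin{itemize}
\item The factor $n\omega_n^{1/n}$ cannot be increased. Take small balls, and recall that $\mu(g_0,t)\to0$ as $t\to0$ [P, 3.1].
\item The exponent $\frac1n$ of $e^\mu$ cannot be lowered. On a flat torus $\mu(g_0,t)=-\frac n2\ln t+O(1)$ as $t\to\infty$ (use a constant $v$ and Lemma \ref{mulemma}). So for $\Omega=M$ both sides have order $t^{-1/2}$.
\item The power $\frac12$ of $R$ cannot be lowered. Take $\Omega=M$ on a shrinking round sphere and let $t\to T$.
\end{itemize}
We have not tried to optimize $C_n$.

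Theorem A is the Ricci flow counterpart of Brendle's sharp isoperimetric inequality [Br] for complete manifolds with $Ric\ge0$, with $e^\mu$ in the role of the asymptotic volume ratio. It also gives a converse to the familiar estimate of the entropy by the isoperimetric constant, see [P] and [W]. The closest earlier result known to us is due to Tian and Zhang [TZ]. They proved a uniform isoperimetric inequality along the K\"ahler-Ricci flow on Fano manifolds, where Perelman's bounds for the scalar curvature and the Ricci potential are available. Koirala [K] recently proved the sharp Gaussian isoperimetric inequality along the Ricci flow; it concerns conjugate heat kernel measures rather than the Riemannian volume.

Next we pass to the whole range of Sobolev exponents. Let $K(n,p)$ be the best constant in $\|u\|_{np/(n-p)}\le K(n,p)\|\nabla u\|_p$ on ${\bf R}^n$, see [Au] and [Ta].

\head{Theorem B} {\it Let $1\le p<n$. For each $t\in(0,T)$ and all $u\in W^{1,p}(M)$,
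\begin{equation}\label{sobB}
e^{\frac{\mu(g_0,t)}n}\|u\|_{\frac{np}{n-p}}\le K(n,p)\|\nabla u\|_p+C(n,p)\Big\|\sqrt{R+\frac nt}\,u\Big\|_p,
\end{equation}
where the norms and $R$ refer to $g(t)$, and $C(n,p)$ depends only on $n$ and $p$.}
\medskip

Concentrating test functions show, as above, that $K(n,p)$ cannot be decreased. For the static analogue under $Ric\ge0$ see [BK].

Uniform Sobolev inequalities along the Ricci flow with $p=2$ are due to Ye [Y1] and Q.~S.~Zhang [Z], see also Hsu [H]. Chan, Ma and Zhang [CMZ] localized them by means of Bamler's estimates [Ba], with a constant of the form $C(n)e^{-2\nu/n}$ for an entropy bound $\nu$. These arguments do not give the optimal coefficient. Theorem B gives, for $n\ge3$ and $0<\varepsilon\le1$,
\[
\|u\|^2_{\frac{2n}{n-2}}\le e^{-\frac2n\mu(g_0,t)}\int_M\Big[(1+\varepsilon)K(n,2)^2|\nabla u|^2+\frac{C(n)}\varepsilon\Big(R+\frac nt\Big)u^2\Big]dvol.
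\]
We do not know whether $\varepsilon$ can be removed from this squared form. For $1<p<2$, the inequalities in [Y1] and [Y2] are either nonlocal or involve a pointwise or integral lower bound for the Ricci curvature of $g(t)$. They do not cover $p=1$.

The term $\frac nt$ degenerates at $t=0$, and $e^{\mu(g_0,t)}$ may decay exponentially as $t\to\infty$. The next result deals with both ends. Let $\Lambda\ge1$ be such that the initial metric satisfies
\begin{equation}\label{initial}
R_{g_0}\ge-\Lambda,\qquad\|u\|_{\frac n{n-1}}\le\Lambda(\|\nabla u\|_1+\|u\|_1)\quad\mbox{for all }u\in W^{1,1}(M).
\end{equation}
We write $x^+=\max\{x,0\}$.

\head{Theorem C} {\it Let $1\le p<n$. There is a constant $A$, depending only on $n$, $p$ and $\Lambda$, such that for each $t\in[0,T)$ and all $u\in W^{1,p}(M)$ the metric $g(t)$ satisfies
\begin{equation}\label{sobC}
\|u\|_{\frac{np}{n-p}}\le A\sqrt{1+t}\,\big(\|\nabla u\|_p+\|\sqrt{R^+}\,u\|_p\big)+A\|u\|_p.
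\end{equation}}

Suppose that the first eigenvalue $\lambda_0$ of $-\Delta+\frac R4$ is positive for $g_0$. Then it is nondecreasing and $T\le n/(8\lambda_0(g_0))$ by [P], so (\ref{sobC}) is uniform for all time. For $p=2$ one can then use $R^+\le R+\Lambda$ and absorb $\|u\|_2$. Thus Theorem C extends Theorems D and $\mbox{D}^*$ of [Y1] to all $1\le p<n$, with the $L^1$ Sobolev constant of $g_0$ in place of its $L^2$ Sobolev constant.

Theorem A also yields a form of Perelman's noncollapsing theorem in which no constant is lost on small balls.

\head{Theorem D} {\it Let $0<r^2\le t<T$, and assume $R\le r^{-2}$ on a ball $B(x,r)$ of $g(t)$. Then for $0<\rho\le r$
\begin{equation}
|B(x,\rho)|\ge\omega_n\rho^n\exp\Big(\mu(g_0,t)-C(n)\frac\rho r\Big).
\end{equation}}

\head{Theorem E} {\it Assume $T<\infty$. Let $(M_\infty,g_\infty)$ be a smooth pointed limit of $(M,\lambda_ig(t_i))$, where $t_i\to T$ and $\lambda_i\to\infty$. Then for $1\le p<n$ and $u\in C_c^\infty(M_\infty)$
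\begin{equation}
e^{\frac{\mu(g_0,T)}n}\|u\|_{\frac{np}{n-p}}\le K(n,p)\|\nabla u\|_p+C(n,p)\|\sqrt R\,u\|_p.
\end{equation}}

The proofs rest on a functional $E$ which is modelled on the heat flow of a euclidean ball, as the entropies of Perelman [P] and Ni [N] are modelled on the heat flow of a point. At small scales $E$ measures perimeter, and at large scales it approaches the entropy. Its evolution formula has a good sign because of a log-concavity property of Bessel functions.

The heat flow approach to isoperimetry goes back, in the Gaussian case, to Bakry and Ledoux [BL]. Writing a solution in the coordinate of a one-dimensional model is a known device in gradient estimates, see [BQ] and [Ba, Theorem 4.1]. The idea of absorbing Ricci terms by the evolution equation of $R$ is taken from Bamler and Zhang [BZ].

Below, $C$ and $c$ denote positive constants depending only on $n$, and the volume form is omitted.

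\section{The euclidean model}

Let $B\subset{\bf R}^n$ be the unit ball and $G_\tau(x)=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$. Define $F$ by
\[
F\big(\tfrac12|x|^2,\tau\big)=\int_BG_\tau(x-y)\,dy.
\]
Explicitly,
\[
F(q,\tau)=e^{-q/2\tau}\int_BG_\tau(y)\cosh\big(\sqrt{2q}\,y_1/2\tau\big)\,dy.
\]
This is an entire function of $q$, and we shall use it for negative $q$ as well. A prime denotes $\partial_q$ and a dot denotes $\partial_\tau$ at fixed $q$. Set
\[
m=-F',\qquad{\cal L}\chi=n\chi+2q\chi'.
\]
By the heat equation and analytic continuation,
\begin{equation}\label{Fdot}
\dot F=-{\cal L}m\qquad\mbox{for all }q.
\end{equation}
For $x=re_1$, two applications of the divergence theorem give
\[
rm=\int_{\partial B}G_\tau(x-y)y_1=(4\pi\tau)^{-\frac n2}e^{-\frac{r^2+1}{4\tau}}\frac r{2\tau}\int_Be^{ry_1/2\tau}dy.
\]
Hence
\begin{equation}\label{m}
m=\frac{(4\pi\tau)^{-\frac n2}}{2\tau}e^{-\frac{2q+1}{4\tau}}\,\Gamma\Big(\frac q{2\tau^2}\Big),\qquad\Gamma(z):=\int_B\cosh(\sqrt z\,y_1)\,dy.
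\end{equation}
Let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_{n/2}$. They satisfy $ci\le j_i\le Ci$. Poisson's integral and the product formula for Bessel functions [Wa, 3.3 and 15.41] give $\Gamma(z)=\omega_n\prod_i(1+z/j_i^2)$.

Put $a_i=2\tau^2j_i^2$. From now on $q$ ranges over $(-a_1,\infty)$. On this interval $m$ is positive, it tends to $0$ at both ends, and
\begin{equation}\label{beta}
\beta:=-\frac{m'}m=\frac1{2\tau}-\sum_i\frac1{q+a_i},\qquad\gamma:=\beta'=\sum_i\frac1{(q+a_i)^2}.
\end{equation}
In particular $\gamma$ is positive and decreasing in $q$. We set
\[
F_*(\tau)=F(-a_1,\tau),\qquad w=\frac F{F_*},\qquad k=\frac Fm.
\]
Then $F(\cdot,\tau)$ is a decreasing diffeomorphism of $(-a_1,\infty)$ onto $(0,F_*)$.

\begin{lem}\label{basic}
The function $F_*$ is increasing and $F_*>1$. Moreover,
\begin{gather}
m\ge w(1-w)\max_qm,\label{conc}\\
k\ge2\tau,\qquad0\le-k'=1-\beta k\le\min\Big\{\frac1{1-w},\,\gamma k^2\Big\},\label{k}\\
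\frac qk\ge-\ln F+\ln\omega_n-\frac n2\ln(4\pi\tau)-\frac1{4\tau}.\label{qk}
\end{gather}
\end{lem}
\Pf At $q=-a_1$ we have $m=0$ and $m'>0$. Hence (\ref{Fdot}) gives $\frac d{d\tau}F_*=2a_1m'(-a_1)>0$. Since $F_*>F(0,\tau)$ and $F(0,\tau)\to1$ as $\tau\to0$, it follows that $F_*>1$.

As a function of $F\in(0,F_*)$, $m$ has derivative $\beta$. So it is concave, and it vanishes at both ends. This gives (\ref{conc}) and $-\frac m{F_*-F}\le\beta\le\frac mF$. Since $k'=\beta k-1$, we get $0\le-k'\le\frac1{1-w}$. Next, $m=\int_q^\infty\beta m\le F/2\tau$. Since $\gamma$ and $k$ are nonincreasing,
\begin{align*}
-mk'=m-\beta F&=\int_q^\infty(\beta(s)-\beta(q))m(s)\,ds\\
&\le\gamma\int_q^\infty(s-q)m(s)\,ds=\gamma\int_q^\infty F(s)\,ds\le\gamma kF.
\end{align*}
This proves (\ref{k}). Finally, $-\ln F$ has derivative $1/k$ and is therefore convex. So $q/k\ge\ln F(0,\tau)-\ln F$, and $F(0,\tau)\ge\omega_n(4\pi\tau)^{-n/2}e^{-1/4\tau}$. \qed

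The next two lemmas are proved in Appendix A.

\begin{lem}\label{large}
There is $\tau_1=\tau_1(n)\ge1$ with the following property. If $\tau\ge\tau_1$, then $F_*>e^n$, and wherever $F\le e^n$ we have $k-2\tau\le C$ and $\gamma k^3\le C$.
\end{lem}

\begin{lem}\label{small}
For $0<\tau\le\tau_1$ and $q>-a_1$,
\begin{gather}
w(1+q^+)^2\le C,\qquad\gamma\ge c\,\tau^{-1}(1+q^+)^{-\frac32},\label{s1}\\
c\,w(1-w)\le\sqrt\tau\,m\le C\sqrt{w(1-w)},\label{s2}\\
(1-2q)m\le CF.\label{s3}
\end{gather}
\end{lem}

Note also that $w\le F\le Cw$ for $\tau\le\tau_1$, because $1<F_*\le F_*(\tau_1)$.

\section{The isoperimetric entropy}

Let $g$ be a metric on $M$, let $\tau>0$, and let $v$ be a smooth function with $0<v<F_*(\tau)$. Define a function $q$ on $M$ by $v=F(q,\tau)$. Then $m,\beta,\gamma,k,w$ become functions on $M$ as well. We define
\begin{equation}\label{E}
E(g,v,\tau)=\int_M\Big[\frac m2\big(|\nabla q|^2+2q\big)-(n-1)v\Big].
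\end{equation}
Since $\nabla v=-m\nabla q$, we can also write
\begin{equation}\label{E2}
E(g,v,\tau)=\int_M\Big[\frac k2\frac{|\nabla v|^2}v+\frac qkv-(n-1)v\Big].
\end{equation}
The deviation from the model $q=\frac12|x|^2$ is measured by
\[
P=|\nabla q|^2-2q,\qquad H=\nabla^2q-g,\qquad D={\rm tr}\,H=\Delta q-n.
\]
For each function $\chi$ of $q$ we have
\begin{equation}\label{div}
{\rm div}(\chi\nabla q)={\cal L}\chi+\chi D+\chi'P.
\end{equation}

\begin{theo}\label{formula}
Let $\partial_\tau g=2Ric$. Let $S=R+\kappa$ for a constant $\kappa$, and let $\xi=\xi(q,\tau)$ be smooth. Assume that $v=F(q,\tau)$ solves
\begin{equation}\label{veq}
\partial_\tau v=\Delta v-S\xi.
\end{equation}
Set $\zeta=m+\xi'$ and $\eta=\zeta+\frac12(\beta\xi-m)$. Then
\begin{equation}\label{dE}
\begin{split}
\frac{dE}{d\tau}+\kappa E={}&-\int_M\Big[m|H|^2+\frac{m\gamma}2P^2+2\xi\langle Ric,H\rangle+2\zeta Ric(\nabla q,\nabla q)\Big]\\
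&+\int_M\Big[S\big(\eta P+2q\zeta+n\xi-(n-1)F\big)-2R\xi\Big].
\end{split}
\end{equation}
\end{theo}
\Pf The integrand in (\ref{E}) is $e=\frac12mP+2qm-(n-1)F$. Write $\frac{dE}{d\tau}=I_1+I_2+I_3$, where the terms come from the variation of $q$, of the model, and of $g$ respectively.

By (\ref{Fdot}) and (\ref{div}), the equation (\ref{veq}) reads $\partial_\tau q=D-\beta P+S\xi/m$. The variational derivative of $E$ with respect to $q$ is $-m(D-\frac12\beta P)$. Hence
\[
I_1=-\int_Mm(D-\beta P)(D-\tfrac12\beta P)-\int_MS\xi(D-\tfrac12\beta P).
\]
Using $\dot m=-\dot F'$, then (\ref{Fdot}), and then (\ref{div}) with $\chi=\dot F+m$, we get
\begin{align*}
I_2&=-\int_M\big[\tfrac12\dot F'P+{\cal L}(\dot F+m)\big]=\int_M\big[(\dot F+m)D+(\tfrac12\dot F'+m')P\big]\\
&=-\int_M\big[({\cal L}m-m)D+\tfrac12{\cal L}(m')P\big].
\end{align*}
Bochner's formula takes the form
\[
\tfrac12\Delta P=|H|^2+D+\nabla q\cdot\nabla D+Ric(\nabla q,\nabla q).
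\]
We multiply by $m$, integrate by parts, and apply (\ref{div}) with $\chi=m'$ and $\chi=m$. The result is
\[
\int_Mm\big[|H|^2+Ric(\nabla q,\nabla q)\big]=-I_2+\int_M\big[mD^2+\tfrac32m'DP+\tfrac12m''P^2\big].
\]
Since $m'=-\beta m$ and $m''=(\beta^2-\gamma)m$, the last integrand equals $m(D-\beta P)(D-\frac12\beta P)-\frac12m\gamma P^2$. Therefore
\begin{equation}\label{static}
I_1+I_2=-\int_Mm\big[|H|^2+Ric(\nabla q,\nabla q)+\tfrac12\gamma P^2\big]-\int_MS\xi(D-\tfrac12\beta P).
\end{equation}
The variation of the metric gives
\[
I_3+\kappa E=\int_M\big[-mRic(\nabla q,\nabla q)+Se\big].
\]
Finally, the Bianchi identity $2\,{\rm div}\,Ric=\nabla S$ implies $2\int_M\langle Ric,\nabla(\xi\nabla q)\rangle=\int_MS\,{\rm div}(\xi\nabla q)$. By (\ref{div}) this means
\[
-\int_MS\xi D=\int_M\big[S({\cal L}\xi+\xi'P)-2\xi\langle Ric,H\rangle-2R\xi-2\xi'Ric(\nabla q,\nabla q)\big].
\]
Substituting this into (\ref{static}) and adding $I_3+\kappa E$ yields (\ref{dE}). \qed

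For the heat equation on a fixed manifold with $Ric\ge0$, the computation (\ref{static}) with $\xi=0$ shows that $E$ is nonincreasing.

\section{The isoperimetric inequality along the Ricci flow}

For large $\tau$ we shall use the conjugate heat equation, which is the case $\xi=F$, $\kappa=0$. For small $\tau$ this choice is unsuitable, because $F/m$ is very large where $w$ is close to $1$. There we take
\begin{equation}\label{xi}
\xi=F(1-w)^{\frac34}.
\end{equation}

\begin{lem}\label{coeff}
For $\xi$ as in (\ref{xi}) and $\tau\le\tau_1$ we have $\zeta\ge0$ and
\begin{gather}
\frac{\xi^2}m+\frac{\zeta^2+\eta^2}{m\gamma}\le C\sqrt\tau\,w,\label{c1}\\
q^+\zeta\le C\frac w{\sqrt\tau},\qquad\sqrt{q^+}\,\zeta\le Cm\sqrt w\,(1-w)^{-\frac38}.\label{c2}
\end{gather}
\end{lem}
\Pf The bound for $\xi^2/m$ follows from (\ref{s2}). Put $Z=mw(1-w)^{-1/4}$ and $Z_1=m(1-(1-w)^{3/4})$. Then $0\le Z_1\le Z$ and
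\[
\zeta=Z_1+\tfrac34Z,\qquad\eta=\zeta-\tfrac12Z_1+\tfrac12(1-w)^{\frac34}mk'.
\]
So (\ref{s1}) and (\ref{s2}) give (\ref{c2}), and also
\[
\frac{Z^2}{m\gamma}=\frac{mw^2}{\gamma\sqrt{1-w}}\le C\sqrt\tau\,w^2(1+q^+)^{\frac32}\le C\sqrt\tau\,w.
\]
It remains to treat the last term of $\eta$. If $w\ge\frac12$, its absolute value is at most $Z$ by (\ref{k}). If $w\le\frac12$, then (\ref{k}) gives $(k')^2\le2\gamma k^2$. Hence $(mk')^2/(m\gamma)\le2F^2/m\le C\sqrt\tau\,w$. \qed

\begin{theo}\label{short}
Let $\partial_\tau g=2Ric$ on $M\times[0,\bar\tau]$, where $0<\bar\tau\le\tau_1$. Assume $R\ge-\kappa/2$ with $0<\kappa\le2$, and set $S=R+\kappa$. Let $\Omega$ be a domain, and let $|\Omega|$, $|\partial\Omega|$ and $L=\int_\Omega\sqrt S$ be computed at $\tau=0$. Then there is a smooth function $v$ with $0<v<1$ such that at $\tau=\bar\tau$
\begin{gather}
E(g,v,\bar\tau)\le|\partial\Omega|-(n-1)|\Omega|+CL,\label{p1}\\
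\Big|\int_Mv-|\Omega|\Big|\le C\sqrt{\bar\tau}\,L,\qquad\sqrt{\bar\tau}\int_MSv\le CL.\label{p2}
\end{gather}
\end{theo}
\Pf The hypotheses imply $L>0$ and
\begin{equation}\label{S}
|R|\le S,\qquad\kappa\le2\sqrt S,\qquad S^2\le2n|Ric|^2+8S.
\end{equation}

\head{Part 1. The solution.} Choose a smooth $q_0\ge\frac14$ with $\Omega=\{q_0<\frac12\}$, $\partial\Omega=\{q_0=\frac12\}$, and $|\nabla q_0|=1$ on $\partial\Omega$ at $\tau=0$. For small $\varepsilon>0$ we solve (\ref{veq}) with the choice (\ref{xi}), namely
\[
\partial_\tau v=\Delta v-Sv(1-v/F_*)^{\frac34},\qquad v(\varepsilon)=F(q_0,\varepsilon).
\]
The maximum principle gives $0<v<1<F_*$. Hence the solution exists and is smooth on $[\varepsilon,\bar\tau]$.

As $\varepsilon\to0$, $v(\varepsilon)$ tends almost everywhere to the characteristic function of $\Omega$. Moreover, $m(\cdot,\varepsilon)\to0$ locally uniformly on $(0,\infty)\setminus\{\frac12\}$, and its integral over a neighborhood of $\frac12$ tends to $1$. By the coarea formula,
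\begin{equation}\label{start}
E(\varepsilon)\to|\partial\Omega|-(n-1)|\Omega|.
\end{equation}
Also $\int_Mv\to|\Omega|$ and $\int_M\sqrt S\,v\to L$ at $\tau=\varepsilon$. In what follows $\varepsilon$ is sufficiently small.

\head{Part 2. Integral curvature estimates.} Let $\Xi(w)=w\exp(4-4(1-w)^{1/4})$. Then $w\le\Xi\le e^4w$, and differentiation in $w$ gives
\[
w(1-w)^{\frac34}\Xi_w=\big((1-w)^{\frac34}+w\big)\Xi\ge\Xi,\qquad\Xi_{ww}\ge2(1-w)^{-\frac34}.
\]
Since $F_*$ increases, $\partial_\tau w\le\Delta w-Sw(1-w)^{3/4}$ on $M$. Hence $\phi=\Xi(w)$ satisfies
\begin{equation}\label{phi}
\partial_\tau\phi\le\Delta\phi-R\phi-2(1-w)^{-\frac34}|\nabla w|^2.
\end{equation}
It follows that for each smooth $U\ge0$
\begin{equation}\label{U}
\frac d{d\tau}\int_MU\phi\le\int_M(\partial_\tau U+\Delta U)\phi-2\int_MU(1-w)^{-\frac34}|\nabla w|^2.
\end{equation}
We have $(\partial_\tau+\Delta)S=-2|Ric|^2$, and thus $(\partial_\tau+\Delta)\sqrt S\le-|Ric|^2/\sqrt S$. The choice $U=\sqrt S$ yields
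\begin{equation}\label{i1}
\int_\varepsilon^{\bar\tau}\!\int_M\Big[\frac{|Ric|^2}{\sqrt S}w+\sqrt S\,(1-w)^{-\frac34}|\nabla w|^2\Big]\le CL.
\end{equation}

Next set $Y(\tau)=\int_MS\phi$. Let $K_x$ be the solution of $\partial_\tau K=\Delta K-RK$ which starts from the Dirac mass at $x$ when $\tau=\varepsilon$. It has unit mass, and $y=\int_MRK_x$ satisfies $\frac{dy}{d\tau}=-2\int_M|Ric|^2K_x\le-\frac2ny^2$. Therefore $y\le\min\{R(x,\varepsilon),\frac n{2(\tau-\varepsilon)}\}$. By (\ref{phi}) and the comparison principle,
\[
Y(\tau)\le\int_M\Big[\min\Big\{S(x,\varepsilon),\frac n{2(\tau-\varepsilon)}\Big\}+\kappa\Big]\phi(x,\varepsilon)\,dvol_{g(\varepsilon)}(x).
\]
Since $\int_0^\infty s^{-1/2}\min\{S,\frac n{2s}\}\,ds=2\sqrt{2nS}$ and $\kappa\le2\sqrt S$, we obtain
\begin{equation}\label{i2}
\int_\varepsilon^{\bar\tau}\frac{Y(\tau)}{\sqrt\tau}\,d\tau\le CL.
\end{equation}
Now take $U=\sqrt\tau\,S$ in (\ref{U}). By (\ref{i2}), and since $\sqrt\varepsilon\,Y(\varepsilon)\to0$,
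\begin{equation}\label{i3}
\sup_{[\varepsilon,\bar\tau]}\sqrt\tau\,Y+\int_\varepsilon^{\bar\tau}\!\int_M\sqrt\tau\,|Ric|^2w\le CL.
\end{equation}
In particular $|\frac d{d\tau}\int_Mv|\le2\int_MSv\le CL/\sqrt\tau$. This proves (\ref{p2}).

\head{Part 3. The estimate of $E$.} We bound the right hand side of (\ref{dE}) pointwise, using Lemma \ref{coeff}, (\ref{S}) and
\[
|\nabla q|^2\le|P|+\sqrt{2q^+}\,|\nabla q|.
\]
(To check the latter, distinguish whether $|\nabla q|^2\le2q^+$ or not.) The terms containing $H$ satisfy
\[
-m|H|^2-2\xi\langle Ric,H\rangle\le\frac{\xi^2}m|Ric|^2\le C\sqrt\tau\,|Ric|^2w.
\]
The terms containing $P$ satisfy
\begin{align*}
-\frac{m\gamma}2P^2+(2\zeta|Ric|+|\eta|S)|P|&\le\frac{(2\zeta|Ric|+|\eta|S)^2}{2m\gamma}\\
&\le C\sqrt\tau\,(|Ric|^2+S)w.
\end{align*}
Since $m|\nabla q|=F_*|\nabla w|$, we get from (\ref{c2})
\[
2\zeta\sqrt{2q^+}\,|Ric||\nabla q|\le C\Big[\frac{|Ric|^2}{\sqrt S}w+\sqrt S\,(1-w)^{-\frac34}|\nabla w|^2\Big].
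\]
The remaining terms are at most $CSw/\sqrt\tau$. By (\ref{i1}), (\ref{i2}) and (\ref{i3}), each of these bounds has space-time integral at most $CL$. Hence
\[
E(\bar\tau)\le e^{-\kappa(\bar\tau-\varepsilon)}E(\varepsilon)+CL.
\]
Together with (\ref{start}) and $\kappa|\Omega|\le2L$, this gives (\ref{p1}). \qed

\head{Proof of Theorem A}

Write $\mu=\mu(g_0,t)$. The inequality (\ref{iso}) is invariant under parabolic rescaling, so we may assume $|\Omega|=e^\mu\omega_n$. Set $\kappa=2n/t$, $S=R+\kappa$, and $L=\int_\Omega\sqrt S$ at time $t$. At that time $\frac nt\le S\le3(R+\frac nt)$. Hence $L\ge|\Omega|/\sqrt t$, and it suffices to show
\begin{equation}\label{goal}
n|\Omega|\le|\partial\Omega|+CL.
\end{equation}
This is trivial if $t\le\max\{2\tau_1,n\}$ or if $L\ge|\Omega|$, so we exclude these cases.

Consider the backward flow $g(t-\tau)$ for $0\le\tau\le t/2$. On it $R\ge-n/t=-\kappa/2$, and $\kappa\le2$. Let $v$ be given by Theorem \ref{short} with $\bar\tau=\tau_1$. We continue $v$ to $[\tau_1,t/2]$ by the equation $\partial_\tau v=\Delta v-Rv$. Then $V=\int_Mv$ is constant, and $|V-|\Omega||\le CL$. The maximum principle gives $0<v\le e^{n/2}$, so Lemma \ref{large} applies.

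We use Theorem \ref{formula} with $\xi=F$ and with $0$ in place of $\kappa$. In this case $\zeta=0$ and $\eta=\frac12mk'$. Since $\frac d{d\tau}\int_MRv=-2\int_M|Ric|^2v$, the quantity ${\cal E}=E+\tau\int_MRv$ satisfies
\[
\frac{d{\cal E}}{d\tau}=\int_M\Big[-m|H+kRic|^2+(k-2\tau)|Ric|^2v-\frac{m\gamma}2P^2+\frac{mk'}2RP\Big].
\]
By (\ref{k}), the sum of the last two terms is at most $m(k')^2R^2/(8\gamma)\le\gamma k^3R^2v/8$. Lemma \ref{large} and the constancy of $V$ then give
\[
\frac{d{\cal E}}{d\tau}\le C\int_M|Ric|^2v=-\frac C2\frac d{d\tau}\int_MSv.
\]
Since $S>0$, we infer from (\ref{p1}) and (\ref{p2})
\begin{equation}\label{upper}
{\cal E}(t/2)\le E(\tau_1)+C\int_MSv\Big|_{\tau=\tau_1}\le|\partial\Omega|-(n-1)|\Omega|+CL.
\end{equation}

On the other hand, (\ref{E2}), (\ref{k}) and (\ref{qk}) give
\begin{align*}
{\cal E}\ge{}&\int_M\Big[\tau\Big(\frac{|\nabla v|^2}v+Rv\Big)-v\ln v\Big]\\
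&+V\Big[\ln\omega_n-\frac n2\ln(4\pi\tau)-\frac1{4\tau}-n+1\Big].
\end{align*}
Perelman's monotonicity theorem [P, \S3] says $\mu(g(t/2),t/2)\ge\mu(g_0,t)$. We use $v/V$ as a test function in (\ref{mu}) at $\tau=t/2$. Since $\ln x\ge1-\frac1x$, we obtain
\[
{\cal E}(t/2)\ge V\Big[1+\ln\frac{|\Omega|}V-\frac1{2t}\Big]\ge|\Omega|-\frac{(V-|\Omega|)^2}{|\Omega|}-\frac V{2t}\ge|\Omega|-CL.
\]
The last step uses $|\Omega|/\sqrt t\le L\le|\Omega|$. Combining this with (\ref{upper}) proves (\ref{goal}), and hence (\ref{iso}). The inequality (\ref{sobA}) follows from the case $p=1$ of Lemma \ref{lift} below. \qed

\section{The Sobolev inequalities along the Ricci flow}

We first show that a potential term can be carried through symmetrization without affecting the leading constant.

\begin{lem}\label{lift}
Let $g$ be a metric on $M$, let $\theta>0$, and let $h\ge0$ be continuous. Assume
\[
n(\theta\omega_n)^{\frac1n}|\Omega|^{\frac{n-1}n}\le|\partial\Omega|+\int_\Omega h
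\]
for all domains $\Omega$. Then for $1\le p<n$ and $u\in W^{1,p}(M)$
\[
\theta^{\frac1n}\|u\|_{\frac{np}{n-p}}\le K(n,p)\|\nabla u\|_p+C(n,p)\|hu\|_p,
\]
where $C(n,1)=K(n,1)=(n\omega_n^{1/n})^{-1}$.
\end{lem}
\Pf Put $p^*=\frac{np}{n-p}$. By approximating $|u|$ we may assume that $u$ is a positive Morse function. For $0<s<\max u$ set
\begin{gather*}
V(s)=|\{u>s\}|,\qquad I(s)=n(\theta\omega_n)^{\frac1n}V(s)^{\frac{n-1}n},\\
a(s)=|\partial\{u>s\}|,\qquad b(s)=\int_{\{u>s\}}h.
\end{gather*}
Then $I\le a+b$ for all but finitely many $s$. If $p=1$, we integrate in $s$ and use the coarea formula and Minkowski's inequality $\|u\|_{n/(n-1)}\le\int V^{(n-1)/n}ds$.

Let $p>1$. We have $u\le\Psi_1(u)+\Psi_2(u)$, where
\[
\Psi_1(s)=\int_0^s\min\{1,a/I\},\qquad\Psi_2(s)=\int_0^sb/I.
\]
Let $u^*$ be the radially decreasing function on the euclidean ball of volume $|M|/\theta$ with $\theta|\{u^*>s\}|=V(s)$. On a regular level, $|\nabla u^*|=I/|V'|$. Since $\Psi_1(\min u)=0$, the function $\Psi_1(u^*)$ extends by zero to a continuous function on ${\bf R}^n$. It is $C^1$ away from the origin and finitely many spheres. The coarea formula and H\"older's inequality give
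\[
\theta\int_{{\bf R}^n}|\nabla\Psi_1(u^*)|^p\le\int_{\min u}^{\max u}a^p|V'|^{1-p}ds\le\int_M|\nabla u|^p.
\]
Hence the euclidean Sobolev inequality yields
\[
\|\Psi_1(u)\|_{p^*}=\theta^{\frac1{p^*}}\|\Psi_1(u^*)\|_{p^*}\le\theta^{-\frac1n}K(n,p)\|\nabla u\|_p.
\]

The map $\sigma(x)=V(u(x))$ sends the volume measure to the Lebesgue measure on $(0,|M|)$. Since $I$ is nonincreasing, Fubini's theorem gives
\begin{align*}
\Psi_2(u(x))&=\int_Mh(y)\int_0^{\min\{u(x),u(y)\}}\frac{ds}{I(s)}\,dy\\
&\le C\theta^{-\frac1n}\int_M\frac{h(y)u(y)\,dy}{\max\{\sigma(x),\sigma(y)\}^{1-\frac1n}}
\le C\theta^{-\frac1n}\int_0^{|M|}\frac{f(s)\,ds}{|\sigma(x)-s|^{1-\frac1n}}.
\end{align*}
Here $f(\sigma)$ is the conditional expectation of $hu$ given $\sigma$, so $\|f\|_p\le\|hu\|_p$. By the Hardy-Littlewood-Sobolev inequality, convolution with $|s|^{\frac1n-1}$ is bounded from $L^p({\bf R})$ to $L^{p^*}({\bf R})$. Hence $\|\Psi_2(u)\|_{p^*}\le C(n,p)\theta^{-1/n}\|hu\|_p$. \qed

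\head{Proof of Theorem B}

Apply (\ref{iso}) and Lemma \ref{lift} with $\theta=e^{\mu(g_0,t)}$ and $h=C_n\sqrt{R+n/t}$. \qed

For Theorem C we need two lower bounds for $\mu$. The first follows the method of [Y1, Section 3], and the second is a variant of an argument in [CMZ].

\begin{lem}\label{mulemma}
For $0<s\le1$ we have $\mu(g_0,s)\ge-C(n,\Lambda)$. For $0<s<T$ we have
\[
\mu(g(s),s)\ge\mu(g_0,1)-\frac n2\ln s-\frac n{2s}.
\]
\end{lem}
\Pf Let $\|u\|_2=1$ and $x=\|\nabla u\|_2$ with respect to $g_0$. Jensen's inequality and (\ref{initial}), applied to $u^2$, give for $s\le1$
\[
\int_Mu^2\ln u^2\le n\ln(\Lambda(2x+1))\le n\ln\Lambda+2n\sqrt s\,x-\frac n2\ln s.
\]
The first claim follows from $2n\sqrt s\,x\le4sx^2+n^2/4$ and $R_{g_0}\ge-\Lambda$.

For the second, let $v>0$ be any solution of the conjugate heat equation on $[0,s]$ with unit mass. Set ${\cal F}=\int_M(|\nabla v|^2/v+Rv)$ and ${\cal N}=-\int_Mv\ln v$. Then $\frac d{dt}{\cal N}=-{\cal F}$, and $\frac d{dt}{\cal F}\ge\frac2n{\cal F}^2$ by [P, \S1]. Hence ${\cal F}$ is nondecreasing, ${\cal F}(0)\le\frac n{2s}$, and
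\[
s{\cal F}(s)+{\cal N}(s)\ge{\cal N}(0)\ge{\cal F}(0)+{\cal N}(0)-\frac n{2s}.
\]
Since $v(s)$ is arbitrary, the claim follows from (\ref{mu}). \qed

\head{Proof of Theorem C}

By Lemma \ref{lift} it suffices to show that each domain satisfies, at time $t$,
\begin{equation}\label{isoC}
|\Omega|^{\frac{n-1}n}\le C(n,\Lambda)\Big[\sqrt{1+t}\,\Big(|\partial\Omega|+\int_\Omega\sqrt{R^+}\Big)+|\Omega|\Big].
\end{equation}
For $t=0$ this follows from (\ref{initial}). For $t\ge1$ it follows from Theorem A, applied to the flow on $[t/2,t]$, and Lemma \ref{mulemma}.

Let $0<t<1$. Set
\[
\kappa=2\Lambda,\qquad Q=|\partial\Omega|+\int_\Omega\sqrt{R+\kappa},\qquad r=|\Omega|/Q.
\]
Since $R+\kappa\ge\Lambda$, we have $|\Omega|\le Q$ and $\kappa r^2\le2$. We show $|\Omega|^{(n-1)/n}\le C(n,\Lambda)Q$, which implies (\ref{isoC}). Let $\delta=\delta(n)\in(0,1)$ be a constant to be chosen. If $t\ge\delta^2r^2$, then $|\Omega|/\sqrt t\le Q/\delta$, and the claim follows from Theorem A and Lemma \ref{mulemma}.

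If $t<\delta^2r^2$, we rescale the flow by $r^{-2}$, after which $Q=|\Omega|$. We apply Theorem \ref{short} with $\bar\tau=t/r^2$ and with $\kappa r^2$ in place of $\kappa$. It produces a function $v$ on the rescaled initial manifold. By (\ref{E}), (\ref{s3}), (\ref{p1}) and (\ref{p2}),
\[
\int_Mm(|\nabla q|^2+1)\le2E+C\int_Mv\le C|\Omega|.
\]
Hence $w=v/F_*$ satisfies $\int_M|\nabla w|\le C|\Omega|$. By (\ref{s2}) it also satisfies $\int_Mw(1-w)\le C\delta|\Omega|$. In view of (\ref{p2}), we can fix $\delta$ so small that $\int_Mw^2\ge c|\Omega|$. Since $w<1$, scaling back gives, with respect to $g_0$,
\[
\int_Mw^{\frac n{n-1}}\ge c|\Omega|,\qquad\int_M|\nabla w|\le CQ,\qquad\int_Mw\le C|\Omega|\le CQ.
\]
Applying (\ref{initial}) to $w$ proves the claim. \qed

\section{The noncollapsing estimate and blow-up limits}

\head{Proof of Theorem D}

Let $V(\rho)=|B(x,\rho)|$, $\theta=e^{\mu(g_0,t)}$ and $a=C_n\sqrt{n+1}/r$. We apply (\ref{sobA}) to Lipschitz cutoff functions of the distance to $x$. This gives
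\[
n(\theta\omega_n)^{\frac1n}V^{\frac{n-1}n}\le V'+aV
\]
for almost all $\rho<r$. So the increasing function $e^{a\rho/n}V^{1/n}$ has derivative at least $(\theta\omega_n)^{1/n}$ almost everywhere. Hence $V(\rho)\ge\theta\omega_n\rho^ne^{-a\rho}$. \qed

\head{Proof of Theorem E}

For the metric $\lambda_ig(t_i)$, the inequality (\ref{sobB}) holds with the entropy $\mu(g_0,t_i)$ and with $n/(\lambda_it_i)$ in place of $n/t$. The function $\mu(g_0,\tau)+\frac n2\ln\tau$ is finite and concave in $\tau>0$, so $\mu(g_0,t_i)\to\mu(g_0,T)$. Now transplant $u$ to $M$ and let $i\to\infty$. \qed

\appendix
\section{Estimates for the model}

\head{Proof of Lemma \ref{large}}

For $q\ge-a_1/2$ we have $q+a_i\ge\tau^2j_i^2$. So (\ref{beta}) gives $\beta\ge\frac1{2\tau}-C\tau^{-2}$ and $\gamma\le C\tau^{-4}$. If $\tau$ is large, then (\ref{k}) gives $k\le1/\beta\le2\tau+C\le4\tau$ on this range, and hence $\gamma k^3\le C$. Since $-(\ln F)'=1/k$, we also have
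\[
F(-a_1/2,\tau)\ge F(0,\tau)e^{a_1/8\tau}\ge c\,\tau^{-\frac n2}e^{j_1^2\tau/4}.
\]
For large $\tau$ this exceeds $e^n$. Then $F_*>e^n$, and $F\le e^n$ forces $q\ge-a_1/2$. \qed

\head{Proof of Lemma \ref{small}}

Write $r=\sqrt{2q}$ when $q\ge0$. Since $B\subset\{y_1<1\}$,
\begin{equation}\label{tail}
F\le e^{-(r-1)^2/4\tau}\qquad\mbox{for }r\ge1.
\end{equation}
This gives the first bound in (\ref{s1}). For the second, let $N=\tau_1\sqrt{1+q^+}/\tau\ge1$. There are at least $N/2$ indices $i\le N$, and each satisfies $0<q+a_i\le C(1+q^+)$. Now use (\ref{beta}).

The function $F(\frac12,\tau)$ is continuous and positive, and it tends to $\frac12$ as $\tau\to0$. So it is at least some $c_0(n)>0$ on $(0,\tau_1]$. By (\ref{tail}), $F(\frac12+C\sqrt\tau,\tau)\le c_0/2$ for a suitable $C$. Therefore $\max m\ge c/\sqrt\tau$, and (\ref{conc}) gives the lower bound in (\ref{s2}).

Next we claim $|m'|\le C/\tau$. The first and second derivatives of $G_\tau$ have $L^1$ norms at most $C/\sqrt\tau$ and $C/\tau$. For $q\ge\frac18$ the claim thus follows from $F''=r^{-2}(\partial_r^2F-r^{-1}\partial_rF)$. For $-a_1<q\le\frac18$ we use (\ref{m}), the bound $|\Gamma(z)|+|\frac{d\Gamma}{dz}(z)|\le Ce^{\sqrt{z^+}}$, and $a_1/2\tau\le C$. They give
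\begin{equation}\label{inside}
m+|m'|\le C\tau^{-\frac n2-3}e^{-\frac1{16\tau}}\le C,
\end{equation}
which proves the claim. Integrating $(m^2)'=2mm'$ from either end of $(-a_1,\infty)$, we obtain
\[
m^2\le\frac C\tau\min\{F,F_*-F\}.
\]
This gives the upper bound in (\ref{s2}).

The inequality (\ref{s3}) is trivial for $q\ge\frac12$. For $q<\frac12$ we have $F\ge c_0$, so it suffices to bound $(1-2q)m$. For $q\le\frac18$ this follows from (\ref{inside}) and $a_1\le C$. For $\frac18\le q<\frac12$ we use $\int\nabla G_\tau=0$ and $\int|y||\nabla G_\tau|=n$ to get
\[
m\le2|\partial_rF|\le2\int_{|y|\ge1-r}|\nabla G_\tau|\le\frac{2n}{1-r}\le\frac{4n}{1-2q}.
\]
\qed

\begin{thebibliography}{CMZ}
\bibitem[Au]{Au} T.~Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev, J. Differential Geom. 11 (1976).
\bibitem[BL]{BL} D.~Bakry and M.~Ledoux, L\'evy-Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, Invent. Math. 123 (1996).
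\bibitem[BQ]{BQ} D.~Bakry and Z.~Qian, Some new results on eigenvectors via dimension, diameter, and Ricci curvature, Adv. Math. 155 (2000).
\bibitem[BK]{BK} Z.~Balogh and A.~Krist\'aly, Sharp isoperimetric and Sobolev inequalities in spaces with nonnegative Ricci curvature, Math. Ann. 385 (2023).
\bibitem[Ba]{Ba} R.~Bamler, Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093.
\bibitem[BZ]{BZ} R.~Bamler and Q.~S.~Zhang, Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature, arXiv:1501.01291.
\bibitem[Br]{Br} S.~Brendle, Sobolev inequalities in manifolds with nonnegative curvature, Comm. Pure Appl. Math. 76 (2023).
\bibitem[CMZ]{CMZ} P.-Y.~Chan, Z.~Ma and Y.~Zhang, A local Sobolev inequality on Ricci flow and its applications, arXiv:2111.05517.
\bibitem[H]{H} S.-Y.~Hsu, Uniform Sobolev inequalities for manifolds evolving by Ricci flow, arXiv:0708.0893.
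\bibitem[K]{K} R.~Koirala, Sharp Gaussian isoperimetry along a Ricci flow, arXiv:2605.21193.
\bibitem[N]{N} L.~Ni, The entropy formula for linear heat equation, J. Geom. Anal. 14 (2004).
\bibitem[P]{P} G.~Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem[Ta]{Ta} G.~Talenti, Best constant in Sobolev inequality, Ann. Mat. Pura Appl. 110 (1976).
\bibitem[TZ]{TZ} G.~Tian and Q.~S.~Zhang, Isoperimetric inequality under K\"ahler Ricci flow, arXiv:1203.1400.
\bibitem[W]{W} B.~Wang, The local entropy along Ricci flow, Part A: the no-local-collapsing theorems, Camb. J. Math. 6 (2018).
\bibitem[Wa]{Wa} G.~N.~Watson, A Treatise on the Theory of Bessel Functions, 2nd ed., Cambridge University Press, 1944.
\bibitem[Y1]{Y1} R.~Ye, The logarithmic Sobolev inequality along the Ricci flow, arXiv:0707.2424.
\bibitem[Y2]{Y2} R.~Ye, Sobolev inequalities, Riesz transforms and the Ricci flow, arXiv:0709.0512.
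\bibitem[Z]{Z} Q.~S.~Zhang, A uniform Sobolev inequality under Ricci flow, arXiv:0706.1594.
\end{thebibliography}

\end{document}
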